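\documentclass{amsproc}
\usepackage{amssymb}
\makeatletter
\renewcommand{\thesubsection}{\thesection(\@roman\c@subsection)}
\makeatother
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Proposition}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{Remarks}[equation]{Remarks}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\RG}{\mathbf R\Gamma}
\newcommand{\Lo}{\otimes^{\mathbf L}}
\newcommand{\oJ}{\overline J}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}
\newcommand{\sS}{\mathsf S}
\newcommand{\sT}{\mathsf T}

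\begin{document}

\title[Refined Chern-Simons theory at finite level]
{Refined Chern-Simons theory at finite level and compactified Jacobians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Nakajima expressed the large $N$ limit of the $S$ matrix of refined Chern-Simons theory by Euler characteristics on Hilbert schemes of points. We give a geometric realization at finite rank $N$ and level $k$. For every $N$ and $k$, and an infinite set of values of the refinement parameter, $S$ and $T$ are the actions of the Poincar\'e sheaf and the theta line bundle on the equivariant $K$-group of the compactified Jacobian of the curve $x^N=y^k(1+y^r)$. We prove that the relations of $\SL(2,\Z)$ hold in the derived category, and that every product of $S$ and $T$ is represented by a single Cohen-Macaulay sheaf. The last two statements hold for all integral curves with planar singularities.
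\end{abstract}
\maketitle

\section*{Introduction}

The $\SU(N)$ Chern-Simons theory at level $k$ attaches to the torus a finite dimensional representation of $\SL(2,\Z)$, generated by two matrices $S$ and $T$. The entries of $S$ are the invariants of the colored Hopf link, and invariants of torus knots are computed from words in $S$ and $T$. The refined theory of Aganagic and Shakirov \cite{AS} uses instead the matrices of Kirillov \cite{Ki} and Cherednik \cite{Ch}. These are indexed by the partitions in an $(N-1)\times k$ rectangle, and are built from Macdonald polynomials $P_\lambda$ with $q^kt^N=1$.

Nakajima \cite[Theorems 4.3, 4.8]{Na} described the large $N$ limit of $S$, where $u=t^N$ is an independent variable, by Hilbert schemes of points on $X=\C^2$. Up to explicit factors and a change of basis, its entries are the ratios
\[
\frac{\sum_n u^n\chi(X^{[n]},s_\lambda[\mathcal E]\otimes s_\mu[\mathcal E])}
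{\sum_n u^n\chi(X^{[n]},\cO)},
\]
where $\mathcal E$ is the restriction of the universal ideal sheaf to $0\in X$. The level does not appear here, and the matrix has infinite size. He asked how products of $S$ and $T$ can be understood as convolutions, and then whether such a product can be computed by a single cohomology group.

In this paper we remove the limit, and treat both questions at finite rank and level. Take any $N\ge2$, $k\ge1$, and any $r>k$ with $\gcd(N,k+r)=1$. Let $\oJ$ be the compactified Jacobian of the curve
\[
x^N=y^k(1+y^r).
\]
A primitive $Nr$-th root of unity $v$ acts on it, and we put $q=v^N$, $t=v^{-k-r}$. Our main result, Theorem~\ref{main}, says the following.
\begin{enumerate}
\item The equivariant $K$-group of $\oJ$, localized at $v$, is the Hilbert space of the refined theory. The Poincar\'e sheaf acts by $S$, times an explicit scalar, and the theta line bundle $\Theta$ acts by $T$.
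\item Every word in these two operators is represented by one Cohen-Macaulay sheaf on $\oJ\times\oJ$.
\item If $\cV$ is the rank $N$ bundle obtained by restricting the universal sheaf to $\{y=0\}$, then
\[
T_\lambda S_{\lambda\mu}T_\mu=
\frac{\chi(\oJ,\Theta^{-1}\otimes P_\lambda[\cV]\otimes P_\mu[\cV])}{\chi(\oJ,\Theta^{-1})}.
\]
\end{enumerate}
The last formula is the finite level counterpart of Nakajima's theorem. A single projective variety replaces the infinite sum, and the denominator is a monomial. As $r$ varies, these values determine $S$ and $T$ as functions of the refinement parameter. When $\gcd(N,k)=1$ we may also take $r=0$ and generic $v$; the $K$-group is then the block of partitions with size divisible by $N$. For arbitrary parameters, including the large $N$ limit, we show that the Hopf link invariants are the fibers of Cohen-Macaulay sheaves built on products of Hilbert schemes (Theorem~\ref{hopf}).

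Statement (2) comes from a general result, Theorem~\ref{modular}. Mukai \cite{Mu2} found an action of $\SL(2,\Z)$, up to shifts, on the derived category of a principally polarized abelian variety. It was extended to singular curves of genus one by Burban and Kreu{\ss}ler \cite{BK}. For any integral curve with planar singularities, Arinkin \cite{Ar2} constructed the Poincar\'e sheaf from Haiman's isospectral Hilbert scheme, and proved the inversion formula. We prove the remaining relation $(ST)^3=[-g]$ and describe the kernels of all group elements. We rely throughout on Arinkin's results and on his method of Cohen-Macaulay extension. The comparison of a cohomological amplitude with the codimension of a $\delta$-stratum is modeled on Ng\^o's support theorem \cite{Ng}.

Let us mention other related work. At large $N$, torus knot invariants were expressed through Hilbert schemes by Gorsky and Negu\c t \cite{GN}, and Euler characteristics of the kind in Nakajima's formula were studied further in \cite{CNO,Arb}. Finite dimensional representations of Cherednik algebras were realized on homogeneous affine Springer fibers in \cite{VV,OY}. Closest to (1) are the physics papers \cite{FPYY,KSY,DGNPY}, which relate contributions of fixed points in wild Hitchin spaces to modular matrices and to refined Chern-Simons theory. We have not found in the literature an identification of the whole refined $S$ matrix with the Poincar\'e sheaf.

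Section 1 recalls the results we use. Section 2 treats the Hopf link on Hilbert schemes. Section 3 constructs the action of $\SL(2,\Z)$, and Section 4 computes it for the above curves. Notation for partitions is in the appendix. We work over $\C$.

\section{Preliminaries}

\subsection{$S$ and $T$ matrices}

Let $\Pi$ be the set of partitions with $l(\lambda)\le N-1$ and $\lambda_1\le k$. Write $q^\lambda t^\varrho$ for the $N$-tuple $(q^{\lambda_i}t^{(N+1)/2-i})_i$, and $d_\lambda=P_\lambda(t^\varrho;q,t)$. As in \cite[\S\S2,3]{Na}, put
\begin{gather*}
S_{\lambda\mu}=q^{-|\lambda||\mu|/N}d_\lambda P_\mu(q^\lambda t^\varrho;q,t),\qquad
T_\lambda=z_\lambda\,(qt^{N-1})^{|\lambda|/2}q^{-|\lambda|^2/2N},\\
\eta_\mu=\langle P_\mu,P_\mu\rangle''_N=\frac{c'_\mu}{c_\mu}\prod_{s\in\mu}\frac{1-t^Nz_s}{1-qt^{N-1}z_s}.
\end{gather*}
We have $S_{\lambda\mu}=S_{\mu\lambda}$ by \cite[VI(6.6)]{Mac}. The Hilbert space has the basis $\{P_\lambda\}_{\lambda\in\Pi}$, and the normalized operators are
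\[
SP_\lambda=\sum_{\mu\in\Pi}\frac{S_{\lambda\mu}}{\eta_\mu}P_\mu,\qquad TP_\lambda=T_\lambda P_\lambda .
\]
Let $\tilde H_\mu$ denote the modified Macdonald polynomial with parameters $(q,t^{-1})$, and let $\epsilon_\mu=t^{n(\mu)-(N-1)|\mu|/2}$. By \cite[(3.3), Proposition 3.4]{Na},
\begin{equation}\label{Sform}
\frac{S_{\lambda\mu}}{d_\lambda}=q^{-|\lambda||\mu|/N}\frac{\epsilon_\mu}{c_\mu}\tilde H_\mu[1-t^NA_\lambda],\qquad
d_\mu=\frac{\epsilon_\mu}{c_\mu}\prod_{s\in\mu}(1-t^Nz_s).
\end{equation}

\subsection{Hilbert schemes and Haiman's theorems}

Let $\Sigma$ be a smooth quasi-projective surface, and let $\Sigma_n$ be its isospectral Hilbert scheme, with projections $\rho\colon\Sigma_n\to\Sigma^{[n]}$ and $\sigma\colon\Sigma_n\to\Sigma^n$. Then $\rho$ is finite and flat, and $\mathbf R\sigma_*\cO=\cO$ (\cite{H1,H2}; see \cite{Sc} for general $\Sigma$). Let $\cL=\det\cO^{[n]}$. For a sheaf or perfect complex $F$ on $\Sigma$, or a family of them, we put, following \cite{Ar2},
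\[
Q_n(F)=\bigl(\rho_*\mathbf L\sigma^*F^{\boxtimes n}\bigr)^{\mathrm{sgn}}\otimes\cL^{-1}.
\]

On $X=\C^2$ we give the functions $x$, $y$ the weights $t^{-1}$, $q$. The fixed point $I_\mu\in X^{[n]}$ is the ideal generated by the $x^{i-1}y^{\mu_i}$. At this point $\cO^{[n]}$ has weights $z_s$, $s\in\mu$, and the Procesi bundle $\rho_*\cO$ has Frobenius character $\tilde H_\mu$. The cotangent weights are
\begin{equation}\label{cot}
q^{a(s)+1}t^{l(s)},\quad q^{-a(s)}t^{-l(s)-1}\qquad(s\in\mu).
\end{equation}
These are the formulas of \cite[\S1]{Na} with $t$ inverted.

\subsection{Compactified Jacobians and Arinkin's theorems}\label{jac}

Let $C$ be an integral projective curve with planar singularities, of arithmetic genus $g$. Its compactified Jacobian $\oJ$ parametrizes torsion free sheaves $F$ of rank one with $\chi(F)=\chi(\cO_C)$. It is an integral projective local complete intersection of dimension $g$. Line bundles $L$ form an open subset $J$, which acts by translations $\tau_L$. Duality of sheaves gives an involution $\iota$ of $\oJ$.

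We fix a smooth point $\infty\in C$, a line bundle $\kappa$ with $\kappa^2\cong\omega_C$, and a linear algebraic group $G$ acting on $C$ and fixing $\infty$ and the class of $\kappa$. The universal sheaf $\cF$ is trivialized along $\infty$, which makes it equivariant. Write $D(F)=\det\RG(C,F)$. We define equivariant line bundles on $\oJ$ and $J\times\oJ$ by
\begin{gather*}
\Theta_F=D(F\otimes\kappa)^{-1}\otimes D(\kappa),\\
\cS_{(L,F)}=D(L\otimes F)^{-1}\otimes D(L)\otimes D(F)\otimes D(\cO_C)^{-1}.
\end{gather*}
They do not change if $L$, $F$ or $\kappa$ is twisted by a character. Let $\alpha\colon C^{[n]}\to\oJ$ be the Abel map $Z\mapsto I_Z(n\infty)$. It is a projective bundle for $n\gg0$.

We abbreviate ``maximal Cohen-Macaulay'' to MCM, and write $(\ )^\vee$ for the derived dual. An MCM sheaf is the direct image of its restriction to the complement of any closed subset of codimension at least two. The sheaf $\cS$ below is the dual of the one called $\overline P$ by Arinkin.

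\begin{Theorem}[{\cite[Theorems A, C and \S4.1]{Ar2}}]\label{arinkin}
\textup{(1)} $\cS$ extends to a symmetric MCM sheaf on $\oJ\times\oJ$, flat over both factors. The convolution of $\cS$ with $\cS^\vee$ is $\cO_\Delta\otimes\det H^1(\cO_C)[-g]$. The same holds for families of curves.

\textup{(2)} Embed $C$ in a smooth surface $\Sigma$. For every $n$, $Q_n(\cF)$ is an MCM sheaf on $C^{[n]}\times\oJ$, flat over $\oJ$. It is isomorphic to $(\alpha\times1)^*\cS$ on the open set where either $Z$ consists of distinct smooth points, or $Z$ is curvilinear and $F\in J$. The complement has codimension at least two.
\end{Theorem}

In particular $Q_n(\cF)\cong(\alpha\times1)^*\cS$ everywhere if $n\gg0$. Suppose that the action of $G$ extends to $\Sigma$. The isomorphism in (2) is unique up to a scalar, and $G$ acts trivially on the fibers of both sides at $(n\infty,\cO_C)$. Hence it is equivariant.

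We put $\cS_F=\cS|_{\oJ\times\{F\}}$. Let $\sS$ be the integral transform with kernel $\cS$, and let $\sT=\Theta\otimes-$. Both act on the bounded derived category of equivariant coherent sheaves on $\oJ$.

\subsection{Localization}

Suppose that $G\subset\C^*$ is the Zariski closure of the group generated by $v$. For a quasi-projective $G$-scheme $Y$, let $K_v(Y)$ be the Grothendieck group of equivariant coherent sheaves, tensored with $\C$ by evaluating characters at $v$. By \cite[Th\'eor\`eme 2.1]{Th}, $K_v(Y^G)\cong K_v(Y)$.

For an isolated fixed point $p$, let $\ell_p(E)$ be the coefficient of $[\cO_p]$ in $[E]$. It is unchanged by restriction to an invariant neighborhood and by direct image under a closed embedding, and it is multiplicative for external products. If $Y$ is smooth at $p$, then
\begin{equation}\label{loc1}
\ell_p(E)=\ch(E\Lo\C_p)/\det(1-v\mid T_p^*Y).
\end{equation}
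Let $\beta\colon Y'\to Y$ be equivariant, and smooth at an isolated fixed point $p'$ over $p$, with relative cotangent space $T^*_\beta$. Applying \eqref{loc1} to the fiber of $\beta$ gives
\begin{equation}\label{loc2}
\ell_p(E)=\det(1-v\mid T^*_\beta)\,\ell_{p'}(\beta^*E).
\end{equation}
If $Y$ is projective with finitely many fixed points, the trace $\chi(Y,E)$ of $v$ on $\RG(Y,E)$ is $\sum_p\ell_p(E)$.

\section{Hopf link invariants as fibers of a sheaf}

In this section the parameters are arbitrary. We let the torus with coordinates $(q,t,u)$ act on the space of polynomials so that the tautological function $(f,p)\mapsto f(p)$ has weight $u^{-1}$. Fix $m,n\ge0$. Let $V$ be one of the following:
\begin{itemize}
\item the space of polynomials of degree at most $m+n$, with the fixed point $f_0=0$;
\item a single nonzero polynomial $f_0$. In this case we replace the torus by the stabilizer of $f_0$.
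\end{itemize}
The first choice corresponds to the large $N$ limit. The stabilizer of $x^N$ is given by $u=t^N$, and that of $x^N-y^k$ by $u=t^N$, $q^kt^N=1$.

Let $Y\subset V\times X^{[m]}$ be the scheme of pairs $(f,I)$ with $f\in I$. On $Y\times X$ let $\cG$ be the cone of $f\colon u^{-1}\cO\to I$. We denote by $\cS^{m,n}$ the direct image of $Q_n(\cG)$ on $V\times X^{[m]}\times X^{[n]}$.

\begin{Theorem}\label{hopf}
$\cS^{m,n}$ is a Cohen-Macaulay sheaf of codimension $m+n$. Its derived fiber at $(f_0,I_\lambda,I_\mu)$ has character
\[
(-u)^{-m-n}z_\lambda^{-1}z_\mu^{-1}\,\tilde H_\mu[1-uA_\lambda]\prod_{s\in\lambda}(1-uz_s).
\]
At $u=t^N$ this is $c_\lambda c_\mu S_{\lambda\mu}$, up to a sign and a monomial.
\end{Theorem}

\begin{proof}
For the first assertion, compare \cite[\S4.1]{Ar2}, where reduced curves are treated. The punctual Hilbert scheme of length $j$ has dimension $j-1$. So the subschemes of length $n$ whose support lies on a given curve form a set of codimension $n$ in $X^{[n]}$. Also, $\{f=0\}$ has codimension at least $m+n$ for the first choice of $V$. It follows that $Y$, the zero scheme of a section of $u\,\cO^{[m]}$, is a local complete intersection of codimension $m$.

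The complex $\cG$ has Tor-amplitude $[-1,0]$. As $\rho$ is finite and flat, $Q_n(\cG)$ has Tor-amplitude $[-n,0]$ on $Y\times X^{[n]}$. It is acyclic unless $f$ vanishes on the support of the second subscheme, a condition of codimension $n$. By the acyclicity lemma it is a Cohen-Macaulay sheaf.

Suppose $f_0\in I_\lambda$. The restriction $\cG_\lambda$ of $\cG$ to this point of $Y$ is represented by a finite complex $U^\bullet\otimes\cO_X$, where $U^\bullet$ has Euler character $A_\lambda-u^{-1}$. The derived fiber of $Q_n(\cG_\lambda)\otimes\cL$ at $I_\mu$ is the sign component of $(\rho_*\cO)_{I_\mu}\otimes(U^\bullet)^{\otimes n}$. Its character is $(\omega\tilde H_\mu)[A_\lambda-u^{-1}]$. Thus
\begin{equation}\label{fiber}
\ch\bigl(Q_n(\cG_\lambda)\Lo\C_{I_\mu}\bigr)=(-u)^{-n}z_\mu^{-1}\tilde H_\mu[1-uA_\lambda].
\end{equation}
The Koszul complex of $Y$ contributes the further factor $\prod_{s\in\lambda}(1-u^{-1}z_s^{-1})$. This gives the formula. If $f_0\notin I_\lambda$, some monomial of $f_0$ lies outside $I_\lambda$. Then $uz_s=1$ for some $s\in\lambda$, and both sides vanish. The last assertion is \eqref{Sform}.
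\end{proof}

By the fixed point expansion in \cite[\S4(i)]{Na}, the part of bidegree $(m,n)$ of the kernel function $Z$ in Nakajima's main theorem is therefore, up to a sign and a monomial, the class of the derived restriction of $\cS^{m,n}\otimes(\cL\boxtimes\cL)$ to $f=0$.

\section{Products of $S$ and $T$}

Here $C$ and $G$ are as in \S\ref{jac}. To a word in $\sS^{\pm1}$, $\sT^{\pm1}$ we assign a matrix by
\[
\sS\mapsto\begin{pmatrix}0&1\\-1&0\end{pmatrix},\qquad
\sT\mapsto\begin{pmatrix}1&1\\0&1\end{pmatrix}.
\]

\begin{Theorem}\label{modular}
\textup{(1)} Up to characters of $G$, there are isomorphisms of equivariant kernels
\[
\sS^2\cong\iota^*[-g],\qquad \iota^*\sT\cong\sT\iota^*,\qquad(\sS\sT)^3\cong[-g].
\]
Hence the kernel of a word depends, up to a shift and a character, only on its matrix $\gamma\in\SL(2,\Z)$.

\textup{(2)} This kernel is a shift of a Cohen-Macaulay sheaf $\cK_\gamma$. Let $(c,d)$ be the bottom row of $\gamma$. If $c=0$, then $\cK_\gamma$ is a line bundle on the graph of the identity or of $\iota$. If $c\ne0$, it is an MCM sheaf of rank $|c|^g$ on $\oJ\times\oJ$, flat over both factors and locally free on $J\times\oJ\cup\oJ\times J$.
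\end{Theorem}

We prove this for a family of curves, and then restrict to $C$.

\subsection{Convolution in a family}

Embed $C$ in a projective space by a large multiple of $\infty$. Consider the scheme of integral curves in this space with planar singularities and $H^1(\cO(1))=0$, together with a smooth point and a square root of the dualizing sheaf. Let $B$ be the connected component of $(C,\infty,\kappa)$. The group $G$ acts on $B$ and fixes this point, and $B$ is smooth over the moduli stack of integral curves with planar singularities.

Let $\pi\colon M\to B$ be the relative compactified Jacobian, $M_\circ\subset M$ the locus of line bundles, and $M^j$, $M_\circ^j$ their fiber powers over $B$. Let $\delta(b)$ be the difference between the arithmetic and geometric genera of the curve over $b$. By \cite[\S\S3,4]{Ar1} and \cite[Corollary B.2]{FGS}, $B$ and $M$ are smooth, $\pi$ is flat, and
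\begin{equation}\label{severi}
\operatorname{codim}\{b\in B\mid\delta(b)\ge\delta\}\ge\delta .
\end{equation}
Thus $M^j$ is Gorenstein, and $M^j\setminus M^j_\circ$ has codimension at least two.

An isomorphism between MCM sheaves therefore needs to be given only for line bundles. There $\cS$ is the inverse of the Deligne pairing. Its bimultiplicativity and Serre duality give equivariant isomorphisms
\begin{equation}\label{bimult}
\begin{gathered}
\cS_{(L\otimes F,F')}\cong\cS_{(L,F')}\otimes\cS_{(F,F')},\qquad
\Theta_{L\otimes F}\cong\Theta_L\otimes\Theta_F\otimes\cS_{(L,F)},\\
(\iota\times1)^*\cS\cong\cS^\vee,\qquad\iota^*\Theta\cong\Theta .
\end{gathered}
\end{equation}
The first two are isomorphisms of sheaves on $M_\circ\times_BM^2$ and $M_\circ\times_BM$.

A kernel $\cK$ on $M^2$ acts by $E\mapsto\mathbf Rp_{1*}(\cK\Lo p_2^*E)$. Composition corresponds to the convolution
\[
\cK*\cK'=\mathbf Rp_{13*}(p_{12}^*\cK\Lo p_{23}^*\cK').
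\]
We write $\doteq$ for an equivariant isomorphism up to an equivariant line bundle from $B$. Since $\pi_*\cO_M=\cO_B$, a linearization of a line bundle pulled back from $B$ descends to $B$. So Theorem~\ref{arinkin}(1) and \eqref{bimult} give
\begin{equation}\label{inv}
\cS*\cS^\vee\doteq\cO_\Delta[-g],\qquad\sS^2\doteq\iota^*[-g],\qquad\iota^*\sT\cong\sT\iota^*.
\end{equation}

\begin{Lemma}\label{bounds}
If $\cK$, $\cK'$ are MCM sheaves on $M^2$, then $\cK*\cK'\in D^{\le g}$ and $(\cK*\cK')^\vee\in D^{\le0}$.
\end{Lemma}

\begin{proof}
As $M$ is smooth, $M^3=M^2\times_MM^2$ is locally cut out in $M^2\times M^2$ by a regular sequence. This sequence is also regular on the MCM sheaf $\cK\boxtimes\cK'$. Hence $\cG=p_{12}^*\cK\Lo p_{23}^*\cK'$ is an MCM sheaf, and so is $\cG^\vee$. By duality, $(\cK*\cK')^\vee=\mathbf Rp_{13*}(\cG^\vee\otimes\omega_{p_{13}})[g]$. Both assertions follow, since the fibers of $p_{13}$ have dimension $g$.
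\end{proof}

\subsection{Two vanishing results}

In this subsection we consider a single curve and ignore $G$. We begin with a standard fact. Let $(A,\Theta)$ be a principally polarized abelian variety, and write $\cS_x=\tau_x^*\Theta\otimes\Theta^{-1}$.

\begin{Lemma}\label{semi}
Let $c$, $d$ be nonzero integers, and $E$ a coherent sheaf on $A$ with $\tau_{cx}^*E\cong E\otimes\cS_x^{d}$ for all $x\in A$. Then $H^*(A,E)$ has dimension $|d/c|^{\dim A}\operatorname{rank}E$. It lies in degree $0$ if $d/c>0$, and in degree $\dim A$ if $d/c<0$.
\end{Lemma}

\begin{proof}
Let $[c]$ denote multiplication by $c$. The sheaf $[c]^*E\otimes\Theta^{-cd}$ is translation invariant. Hence it is an iterated extension of line bundles in $\Pic^0(A)$ \cite[Theorem 4.17]{Mu1}. Now use that $E$ is a summand of $[c]_*[c]^*E$, and that $\chi([c]^*E)=c^{2\dim A}\chi(E)$.
\end{proof}

The next proposition is the key step. Call a coherent sheaf $\cG$ on $\oJ$ \emph{good} if $\tau_L^*\cG\cong\cG\otimes\cS_L$ for every $L\in J$.

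\begin{Proposition}\label{ampl}
If $C$ has geometric genus $g-\delta$ and $\cG$ is good, then $H^i(\oJ,\cG)=0$ for $i>\delta$.
\end{Proposition}

\begin{proof}
Let $\psi\colon\tilde C\to C$ be the normalization and $\mathfrak c$ the conductor. Let $Y$ be the reduced scheme of pairs $(E,F)$, where $E\in\Pic(\tilde C)$ and $F$ is an $\cO_C$-module with
\[
\mathfrak c\,\psi_*E\subset F\subset\psi_*E,\qquad\chi(F)=\chi(\cO_C).
\]
Only finitely many degrees of $E$ occur, and $Y$ is closed in a relative Quot scheme. So $Y$ is projective. The group $J$ acts on it by tensor product, and the projections $h\colon Y\to\oJ$ and $\phi\colon Y\to\Pic(\tilde C)$ are equivariant.

Regard $F\in\oJ$ as a fractional ideal. Then $h^{-1}(F)$ consists of fractional ideals $E$ of $\tilde C$, all lying between $\cO_{\tilde C}F$ and $\mathfrak c^{-1}\cO_{\tilde C}F$, and it contains $\cO_{\tilde C}F$. Thus $h$ is finite and surjective. The group $J$ acts transitively on each component of $\Pic(\tilde C)$, which has dimension $g-\delta$. So all fibers of $\phi$ have dimension at most $\delta$.

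Fix $L\in J$. It is trivial on the finite scheme defined by $\mathfrak c$, so $\psi_*E/F$ is unchanged by tensoring with $L$. Hence, as line bundles on $Y$,
\[
D(F)\otimes D(F\otimes L)^{-1}\cong D(\psi_*E)\otimes D(\psi_*E\otimes L)^{-1}.
\]
This means $h^*\cS_L\cong\phi^*\cS_{\psi^*L}$, where we identify each component of $\Pic(\tilde C)$ with the Jacobian of $\tilde C$.

For a good sheaf $\cG$, write $\mathcal Hom(h_*\cO_Y,\cG)=h_*\cG'$. Then $\tau_L^*\cG'\cong\cG'\otimes h^*\cS_L$. So each $R^j\phi_*\cG'$ satisfies the assumption of Lemma~\ref{semi} with $c=d=1$, and has no higher cohomology. It is zero for $j>\delta$. We conclude that
\begin{equation}\label{cover}
H^i(\oJ,\mathcal Hom(h_*\cO_Y,\cG))=0\qquad(i>\delta).
\end{equation}

Suppose that the proposition fails. Let $i>\delta$ be the largest degree in which some good sheaf has cohomology. Among good sheaves with $H^i\neq0$, choose $\cG$ with maximal annihilator. Let $\mathfrak r$ be the ideal of its reduced support, which is $J$-invariant. If $\mathfrak r\cG\ne0$, then $\mathfrak r\cG$ and $\cG/\mathfrak r\cG$ are good and have strictly larger annihilators, a contradiction. So $\mathfrak r\cG=0$.

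Since $h$ is surjective, the evaluation at $1$,
\[
e\colon\mathcal Hom(h_*\cO_Y,\cG)\to\cG,
\]
is then surjective at the generic points of the support. Its formation commutes with translations and with twists by line bundles, so its kernel, image and cokernel are good. The choice of $\cG$ gives $H^i(\operatorname{coker}e)=0$. The choice of $i$ gives $H^{i+1}(\ker e)=0$, and then $H^i(\operatorname{im}e)=0$ by \eqref{cover}. Thus $H^i(\cG)=0$, a contradiction.
\end{proof}

The second vanishing result uses Haiman's theorem.

\begin{Lemma}\label{theta}
For every $F\in\oJ$, $\RG(\oJ,\cS_F\otimes\Theta)$ is one dimensional and lies in degree $0$.
\end{Lemma}

\begin{proof}
Take $n\gg0$ and embed $C$ in a projective space by $E=\kappa(n\infty)$. By \cite{AK}, $C$ lies on a smooth surface $\Sigma$ in this space, and $E$ extends to $\Sigma$. We can compute the cohomology after pulling back by the projective bundle $\alpha$. We have $\alpha^*\cS_F\cong Q_n(F)$, and the sequence $0\to I_Z\otimes E\to E\to E|_Z\to0$ on $C$ gives $\alpha^*\Theta\cong\det E^{[n]}$. Since $\rho^*(\det E^{[n]}\otimes\cL^{-1})\cong\sigma^*E^{\boxtimes n}$, we get
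\[
Q_n(F)\otimes\det E^{[n]}\cong\bigl(\rho_*\mathbf L\sigma^*(F\otimes E)^{\boxtimes n}\bigr)^{\mathrm{sgn}}.
\]
By $\mathbf R\sigma_*\cO=\cO$, the cohomology of this sheaf is $\bigwedge^n\RG(C,F\otimes E)$. Finally $H^1(F\otimes E)=0$ and $\dim H^0(F\otimes E)=n$.
\end{proof}

\subsection{The braid relation}

We return to the family. Subscripts $1$, $2$ denote pull-backs from the factors of $M^2$.

\begin{Proposition}\label{braid}
$\cS*(\Theta_1\otimes\cS)\doteq\Theta_1^{-1}\otimes\cS^\vee\otimes\Theta_2^{-1}$.
\end{Proposition}

\begin{proof}
Let $\cK$ be the left hand side. It is symmetric in the two factors. By Lemma~\ref{theta} and base change, $\mathcal T=\mathbf Rp_{2*}(\Theta_1\otimes\cS)$ and $\mathbf R\pi_*\Theta$ are line bundles. For a line bundle $L$, \eqref{bimult} gives
\[
\cS_{(L,F)}\otimes\Theta_F\otimes\cS_{(F,F')}\cong
\Theta_L^{-1}\otimes\cS_{(L,F')}^{-1}\otimes\Theta_{L\otimes F}\otimes\cS_{(L\otimes F,F')}.
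\]
We push forward along $F$, after translating by $L$. The result is $\cK\cong\Theta_1^{-1}\otimes\cS^{-1}\otimes\mathcal T_2$ on $M_\circ\times_BM$. The same translation argument gives $\mathcal T\cong\Theta^{-1}\otimes\pi^*\pi_*\Theta$ on $M_\circ$. Therefore $\cK$ is a line bundle on $W=M_\circ\times_BM\cup M\times_BM_\circ$, and the proposition holds on $M_\circ^2$.

The derived fiber of $\cK$ at a closed point $(F,F')$ over $b$ is $\RG(M_b,\cS_F\Lo\cS_{F'}\otimes\Theta)$. The sheaves $\cS_F$, $\cS_{F'}$ are translation invariant by \eqref{bimult}, so every $\mathcal Tor_j(\cS_F,\cS_{F'})\otimes\Theta$ is good. By Proposition~\ref{ampl} and Nakayama's lemma, the stalk of $\cK$ at this point lies in degrees $\le\delta(b)$. The same then holds at a nonclosed point, as one sees from a general closed point of its closure.

Let $p\notin W$ be any point, lying over $b$, and let $e=\dim\cO_{M^2,p}$. The complement of $W$ has codimension at least two in each fiber over $B$. So $e\ge\delta(b)+2$ by \eqref{severi}. By local duality, $H^i_p(\cK^\vee)$ is the Matlis dual of $H^{e-i}(\cK)_p$. Hence
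\[
H^i_p(\cK^\vee)=0\qquad(i\le1).
\]
This also holds for $p\in W\setminus M_\circ^2$, where $\cK^\vee$ is a line bundle and $e\ge2$.

Let $j$ be the inclusion of $M^2_\circ$. The vanishing just proved shows that $\cK^\vee\to\mathbf Rj_*j^*\cK^\vee$ is an isomorphism on cohomology in degrees $\le0$. But $\cK^\vee\in D^{\le0}$ by Lemma~\ref{bounds}. Thus $\cK^\vee=j_*j^*\cK^\vee\doteq\Theta_1\otimes\cS\otimes\Theta_2$, since the last sheaf is MCM. Dualizing completes the proof.
\end{proof}

The left hand side of Proposition~\ref{braid} is the kernel of $\sS\sT\sS$. We compose with $\sT\sS\sT$ and use \eqref{inv} to get $(\sS\sT)^3\doteq[-g]$. The relations $S^4=(ST)^3=[S^2,T]=1$ present $\SL(2,\Z)$. This proves Theorem~\ref{modular}(1), already over $B$.

\subsection{Arbitrary products}

We prove Theorem~\ref{modular}(2) over $B$, by induction on $|c|$. The idea is to write a kernel as a convolution in two ways, each of which supplies one of the two bounds in Lemma~\ref{bounds}.

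If $c=0$, then $\gamma$ is the matrix of $\sT^i$ or $\sS^2\sT^i$. If $|c|=1$, it is the matrix of $\sT^i\sS^{\pm1}\sT^j$. In these cases the kernel is a shift of a sheaf of the required support and rank, by \eqref{inv}.

For the inductive step we need a fact about a smooth curve of the family, with Jacobian $A$. Fix $x\in A$. For a column vector $\xi=(i,j)\in\Z^2$, let $U_\xi$ be the functor $\cS_x^i\otimes\tau_{-jx}^*(-)$. If a word $\Phi$ has matrix $\gamma$, there is an isomorphism of kernels $\Phi U_\xi\cong U_{\gamma\xi}\Phi$. Indeed, for $\sS$ and $\sT$ this is \eqref{bimult}. Take $\xi=(d,-c)$, so that $\gamma\xi=(1,0)$. We find that $E=\cK_\gamma|_{\{0\}\times A}$ satisfies
\begin{equation}\label{slope}
\tau_{cx}^*E\cong E\otimes\cS_x^d .
\end{equation}

Now suppose $|c|\ge2$. As $c$ and $d$ are coprime, there are two integers $j_+$, $j_-$ such that $c_\pm=d-j_\pm c$ satisfy
\[
0<|c_\pm|<|c|,\qquad -c/c_+>0>-c/c_- .
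\]
Let $\gamma_\pm$ be $\gamma$ multiplied on the right by the matrix of $\sT^{-j_\pm}\sS^{-1}$. Its bottom row is $(c_\pm,-c)$. By induction $\cK_{\gamma_\pm}$ is an MCM sheaf of rank $|c_\pm|^g$. By (1), the two complexes
\[
\cK_\pm=(\cK_{\gamma_\pm}*\cS)\otimes\Theta_2^{j_\pm}
\]
both represent $\gamma$, and agree up to a shift and a line bundle from $B$.

To find the shift, we compare the derived fibers at $(0,0)\in A\times A$. They are $\RG(A,\cK_{\gamma_\pm}|_{\{0\}\times A})$. By \eqref{slope} and Lemma~\ref{semi} both have dimension $|c|^g$. The first lies in degree $0$ and the second in degree $g$. Hence
\[
\cK_+\doteq\cK_-[g].
\]
Lemma~\ref{bounds} for $\cK_-$ now gives $\cK_+\in D^{\le0}$, and for $\cK_+$ it gives $\cK_+^\vee\in D^{\le0}$. The dual of an object of $D^{\le0}$ lies in $D^{\ge0}$. So both $\cK_+$ and $\cK_+^\vee$ are sheaves, which means that $\cK_\gamma:=\cK_+$ is MCM. Its rank is $|c|^g$.

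An MCM sheaf on $M^2$ is flat over each factor because $M$ is smooth, and is locally free on the smooth open set $W$. Its restriction to a fiber over $B$ is again MCM, and convolution commutes with derived restriction. This finishes the proof of Theorem~\ref{modular}.

\section{Geometric interpretation at finite level}

\subsection{The curve}

Let $N\ge2$, $k\ge1$, and let $r$ be an integer with $\gcd(N,k+r)=1$. We consider two cases:
\begin{enumerate}
\item[(a)] $r>k$, $G=\mu_{Nr}$, and $v$ is a generator of $G$;
\item[(b)] $r=0$, $G=\C^*$, and $v$ is not a root of unity.
\end{enumerate}
We put $q=v^N$ and $t=v^{-k-r}$, so that $q^kt^N=1$. Fractional powers of $q$ and $t$ are defined by a choice of $v^{1/2}$; in particular $q^{1/N}=v$. For $v=\exp(-2\pi i/Nr)$ these are the parameters of \cite{AS} with $\beta=-(k+r)/N$.

If $q^it^j=1$ with $0\le i\le k$ and $0\le j\le N$, then $N$ divides $j$, and so $(i,j)$ is $(0,0)$ or $(k,N)$. Hence, for $\mu\in\Pi$, the numbers $c_\mu$, $c'_\mu$, $d_\mu$, $\eta_\mu$ are finite and nonzero, and $P_\mu$ is well defined. By \eqref{cot}, $I_\mu$ is an isolated fixed point of $G$ in $X^{[|\mu|]}$.

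The polynomial $f=x^N-y^k(1+y^r)$ has weight $t^{-N}$ for $G$. As $N$ and $k+r$ are coprime, the curve $f=0$ has one place at infinity, and so is integral. Let $C$ be its completion by one smooth point $\infty$. Blowing up $\mathbb P^2$ at infinity gives a smooth $G$-surface $\Sigma\supset X$ containing $C$.

The functions $x$, $y$ have poles of orders $k+r$, $N$ at $\infty$. So $\cO(j\infty)|_\infty$ has weight $v^j$. The space $H^1(\cO_C)$ has weights $v^j$, where $j$ runs over the gaps of the semigroup generated by $N$ and $k+r$. Therefore
\begin{equation}\label{genus}
2g=(N-1)(k+r-1),\qquad qt^{N-1}=v^{1-2g}.
\end{equation}
No gap is divisible by $N$, so we can define
\[
w=\prod_{j\text{ a gap}}(1-v^{-j})^{-1}.
\]
On the affine part, $\omega_C$ is generated by $dy/x^{N-1}$, which has weight $qt^{N-1}$. Thus $\omega_C\cong\cO((2g-2)\infty)$, and we take $\kappa=\cO((g-1)\infty)$.

\subsection{Fixed points}

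For $\lambda\in\Pi$ we have $f\in I_\lambda$. So $I_\lambda$ defines a subscheme $Z_\lambda\subset C$, and a fixed point
\[
F_\lambda=I_{Z_\lambda}(|\lambda|\infty)\in\oJ .
\]
Its module of sections on the affine part is $I_\lambda/(f)$, with the $\C[y]$-basis $x^{i-1}y^{\lambda_i}$, $1\le i\le N$. The restriction of $\cF$ to this point is $v^{-|\lambda|}F_\lambda$, because of the normalization at $\infty$.

Put $\Pi'=\Pi$ in case (a). In case (b), let $\Pi'\subset\Pi$ consist of the partitions with size divisible by $N$. In case (b) the next lemma is well known; cf.\ \cite{Be}.

\begin{Lemma}\label{fixed}
The map $\lambda\mapsto F_\lambda$ is a bijection from $\Pi'$ to $\oJ^G$.
\end{Lemma}

\begin{proof}
Let $F$ be a fixed point, with the linearization given by $\cF$. Filter $\Gamma(C\setminus\infty,F)$ by the order $j$ of the pole at $\infty$. The graded pieces have dimension at most one and weight $v^j$. In each residue class of $j$ modulo $N$, choose an eigenvector with the smallest possible $j$. These $N$ vectors form a $\C[y]$-basis, and the summands they generate are the isotypic components for $\mu_N\subset G$.

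Multiplication by $x$ permutes these components cyclically. So we can index the basis by $\Z/N$ with
\[
xe_i=p_i(y)e_{i+1},\qquad p_1\cdots p_N=y^k(1+y^r).
\]
The cyclic sequence $(p_i)$, up to scalars, is an invariant of $F$. Each $p_i$ is an eigenvector of $G$, hence a power of $y$ times a polynomial in $y^r$. After rotating the indices and rescaling the $e_i$, we therefore have
\[
p_i=y^{k_i}\quad(i<N),\qquad p_N=y^{k_N}(1+y^r),\qquad\textstyle\sum_i k_i=k .
\]
Put $\lambda_i=k_i+\dots+k_{N-1}$. Then $\lambda\in\Pi$, and $e_i\mapsto x^{i-1}y^{\lambda_i}$ is an isomorphism $F\cong F_\lambda$ on the affine part. It extends to $C$ since the degrees agree.

In case (a), $p_N$ is the only term which is not a monomial, so $\lambda$ is unique. In case (b), $(k_i)$ is determined up to rotation. A rotation by one step changes $|\lambda|\equiv\sum_i ik_i$ by $\pm k$ modulo $N$. So exactly one rotation gives an element of $\Pi'$.
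\end{proof}

\subsection{Matrix coefficients}

\begin{Proposition}\label{coeff}
For all $\lambda,\mu\in\Pi$ we have
\[
\ch\Theta_{F_\lambda}=T_\lambda,\qquad
\ell_{F_\mu}(\cS_{F_\lambda})=w\,\frac{S_{\lambda\mu}}{d_\lambda}\,\frac{d_\mu}{\eta_\mu}.
\]
\end{Proposition}

\begin{proof}
Put $m=|\lambda|$ and $n=|\mu|$. Both $F_\lambda\otimes\kappa$ and $\kappa$ are subsheaves of $\kappa(m\infty)$. The quotients have weights $z_s$ $(s\in\lambda)$ and $v^g,\dots,v^{g+m-1}$ respectively. So $\ch\Theta_{F_\lambda}=z_\lambda v^{-m(2g-1+m)/2}$, which is $T_\lambda$ by \eqref{genus}.

For the second formula, consider
\[
\beta\colon C^{[n]}\times J\to\oJ,\qquad(Z,L)\mapsto L\otimes\alpha(Z).
\]
We claim that $\beta$ is smooth at $(Z_\mu,\cO_C)$, with relative cotangent space $H^0(\omega_C|_{Z_\mu})$.

Take $e\gg0$. Let $U$ be the scheme of pairs $(Z,Z')$, where $Z\in C^{[n]}$ and $Z'$ is an effective divisor of degree $e$ in the smooth locus of $C$, disjoint from $Z$. The map $U\to C^{[n]}\times J$ sending $(Z,Z')$ to $(Z,\cO(e\infty-Z'))$ is smooth, with relative tangent space $H^0(\cO(Z'))/\C$. Its composite with $\beta$ is the \'etale map $U\to C^{[n+e]}$ followed by the Abel map. So the composite is smooth, with relative tangent space $\operatorname{Hom}(I_Z,\cO(Z'))/\C$. Now take $(Z,Z')=(Z_\mu,e\infty)$. It follows that $\beta$ is smooth at $(Z_\mu,\cO_C)$, and that its relative tangent space is the quotient of these two spaces. This is $\operatorname{Ext}^1_C(\cO_{Z_\mu},\cO_C)$, since $H^1(\cO(Z'))=0$. Serre duality gives the claim. In particular
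\begin{equation}\label{abel}
\det(1-v\mid T^*_\beta)=\prod_{s\in\mu}(1-qt^{N-1}z_s).
\end{equation}

Over the smooth locus of $\beta$, both $(\beta\times1)^*\cS$ and $Q_n(\cF)\otimes\cS|_{J\times\oJ}$ are MCM sheaves on an open subset of $C^{[n]}\times J\times\oJ$. By Theorem~\ref{arinkin}(2) and \eqref{bimult} they are equivariantly isomorphic outside codimension two, hence everywhere on this subset. Restricting to $F_\lambda$, we get
\[
\beta^*\cS_{F_\lambda}\cong v^{-mn}Q_n(F_\lambda)\boxtimes\cS_{F_\lambda}|_J
\]
near $(Z_\mu,\cO_C)$. The line bundle $\cS_{F_\lambda}|_J$ has trivial weight at $\cO_C$, and the tangent space of $J$ there is $H^1(\cO_C)$. So its local coefficient is $w$.

We compute the other local coefficient on $X^{[n]}$, using \eqref{loc1}, \eqref{cot}, and \eqref{fiber} with $u=t^N$:
\[
\ell_{I_\mu}(Q_n(F_\lambda))
=\frac{(-t^N)^{-n}z_\mu^{-1}\tilde H_\mu[1-t^NA_\lambda]}{c'_\mu\prod_{s\in\mu}(1-q^{-a(s)}t^{-l(s)-1})}
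=\frac{\epsilon_\mu^2}{c_\mu c'_\mu}\tilde H_\mu[1-t^NA_\lambda].
\]
Here we used that the product in the denominator is $(-t)^{-n}q^{-n(\mu^t)}t^{-n(\mu)}c_\mu$. By \eqref{loc2} and \eqref{abel},
\[
\ell_{F_\mu}(\cS_{F_\lambda})=w\Bigl(v^{-mn}\frac{\epsilon_\mu}{c_\mu}\tilde H_\mu[1-t^NA_\lambda]\Bigr)
\Bigl(\frac{\epsilon_\mu}{c'_\mu}\prod_{s\in\mu}(1-qt^{N-1}z_s)\Bigr).
\]
By \eqref{Sform} the two brackets are $S_{\lambda\mu}/d_\lambda$ and $d_\mu/\eta_\mu$.
\end{proof}

\subsection{The main theorem}

The equation $y=0$ defines a Cartier divisor of degree $N$ on $C$. Restricting $\cF$ to it gives a vector bundle of rank $N$ on $\oJ$. Let $\cV$ be this bundle, formally twisted by $t^{(N-1)/2}$. Expanding $P_\lambda$ in Schur functions defines $P_\lambda[\cV]$ as a linear combination of Schur functors of $\cV$.

\begin{Theorem}\label{main}
Assume \textup{(a)} or \textup{(b)}.

\textup{(1)} The classes $\xi_\lambda=d_\lambda[\cO_{F_\lambda}]$, $\lambda\in\Pi'$, form a basis of $K_v(\oJ)$, and
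\[
\sS\xi_\lambda=w\sum_{\mu\in\Pi'}\frac{S_{\lambda\mu}}{\eta_\mu}\xi_\mu,\qquad\sT\xi_\lambda=T_\lambda\xi_\lambda .
\]
In case \textup{(a)}, $P_\lambda\mapsto\xi_\lambda$ thus identifies the whole Hilbert space at rank $N$ and level $k$ with $K_v(\oJ)$, and $wS$, $T$ with $\sS$, $\sT$.

\textup{(2)} A word in these two matrices and their inverses, with image $\gamma\in\SL(2,\Z)$, equals the operator defined by the single Cohen-Macaulay sheaf $\cK_\gamma$, up to a sign and a power of $v$.

\textup{(3)} For all $\lambda,\mu\in\Pi$,
\[
\chi\bigl(\oJ,\Theta^{-1}\otimes P_\lambda[\cV]\otimes P_\mu[\cV]\bigr)=\chi(\oJ,\Theta^{-1})\,T_\lambda S_{\lambda\mu}T_\mu,
\]
and $\chi(\oJ,\Theta^{-1})$ is $(-1)^g$ times a power of $v$.
\end{Theorem}

\begin{proof}
The functor $\sS$ sends the skyscraper sheaf at $F$ to $\cS_F$. So (1) follows from Lemma~\ref{fixed} and Proposition~\ref{coeff}, and (2) from Theorem~\ref{modular}.

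For (3), Theorem~\ref{modular}(1) gives $\sS\sT^{-1}\sS=h\,\sT\sS\sT$ on $K_v(\oJ)$, where $h$ is $(-1)^g$ times a power of $v$. We apply both sides to $[\cO_{F_\lambda}]$ and take the coefficient of $[\cO_{F_\mu}]$. By Proposition~\ref{coeff} this gives
\begin{equation}\label{sts}
w\sum_{\nu\in\Pi'}\frac{S_{\lambda\nu}T_\nu^{-1}S_{\nu\mu}}{\eta_\nu}=h\,T_\lambda S_{\lambda\mu}T_\mu .
\end{equation}
The weights of $\cV$ at $F_\nu$ are the entries of $v^{-|\nu|}q^\nu t^\varrho$. Hence $P_\lambda[\cV]$ has character $S_{\nu\lambda}/d_\nu$ there. Moreover $\cS_{F_\emptyset}=\cO_{\oJ}$, so $\ell_{F_\nu}(\cO_{\oJ})=wd_\nu^2/\eta_\nu$. By localization, the left hand side of \eqref{sts} is the Euler characteristic in (3). The case $\lambda=\mu=\emptyset$ shows that $h=\chi(\oJ,\Theta^{-1})$.
\end{proof}

\begin{Remarks}
(1) For $N=2$, $k=1$, $r=2$, the curve $C\cong\oJ$ is the elliptic curve with an automorphism of order $4$, and $v=\pm\sqrt{-1}$. In the basis of the two fixed points we get
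\[
\sS=\frac1{1-v^{-1}}\begin{pmatrix}1&1\\1&-1\end{pmatrix},\qquad
\sT=\begin{pmatrix}1&0\\0&v^{-1}\end{pmatrix}.
\]
For $v=-\sqrt{-1}$ these are the usual matrices of $\SU(2)$ at level $1$, up to phases.

(2) Assume (a). Multiplication by $P_\lambda[\cV]$ is the diagonal matrix $(S_{\nu\lambda}/S_{\nu\emptyset})_\nu$. By the Verlinde formula of \cite{AS}, it is conjugate under $S$ to the fusion matrix of $\lambda$. So a torus knot invariant is the vacuum coefficient of a product $\gamma'\circ P_\lambda[\cV]\circ\gamma$. If $\gamma$, $\gamma'$ have nonzero lower left entries, then $E=\cK_\gamma|_{\oJ\times\{\cO_C\}}$ and $E'=\cK_{\gamma'}|_{\{\cO_C\}\times\oJ}$ are vector bundles. By \eqref{loc1} at the point $\cO_C$, the coefficient is the single Euler characteristic $\chi(\oJ,E\otimes E'\otimes P_\lambda[\cV])$, up to a sign and powers of $v$ and $w$.

(3) The parameters of \cite{AS} satisfy $t^{1/2}=e^{\pi i/N}v^{-k/2}$, and the entries of $S$ and $T$ are rational functions of $v^{1/2}$. Case (a) covers the infinitely many values $v^{1/2}=\exp(-\pi i/Nr)$, and so determines these functions for all $N$ and $k$. For generic $v$, however, we have constructed the action on a derived category only when $\gcd(N,k)=1$. Otherwise $x^N=y^k$ is reducible, and Theorem~\ref{hopf} applies but Theorem~\ref{modular} does not. We also do not address the dependence of products on $N$, raised in \cite[Remarks 3.9]{Na}.
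\end{Remarks}

\appendix
\section{Partitions}

We follow \cite{Mac} for partitions and symmetric functions. The arm, leg, coarm and coleg lengths of a box $s\in\lambda$ are $a(s)$, $l(s)$, $a'(s)$, $l'(s)$, and $\lambda^t$ is the transpose of $\lambda$. We have $n(\lambda)=\sum_sl(s)=\sum_sl'(s)$ and $n(\lambda^t)=\sum_sa(s)=\sum_sa'(s)$. We put
\begin{gather*}
z_s=q^{a'(s)}t^{-l'(s)},\qquad z_\lambda=\prod_{s\in\lambda}z_s=q^{n(\lambda^t)}t^{-n(\lambda)},\\
A_\lambda=1-(1-q)(1-t^{-1})\sum_{s\in\lambda}z_s,\\
c_\lambda=\prod_{s\in\lambda}(1-q^{a(s)}t^{l(s)+1}),\qquad
c'_\lambda=\prod_{s\in\lambda}(1-q^{a(s)+1}t^{l(s)}).
\end{gather*}
Thus $A_\lambda$ is the character of the derived fiber of $I_\lambda$ at the origin. Square brackets after a symmetric function denote plethystic substitution. The involution $\omega$ sends $s_\lambda$ to $s_{\lambda^t}$, and $(\omega H)[A]=(-1)^nH[-A]$ for $H$ of degree $n$.

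\begin{thebibliography}{DGNPY}

\bibitem[AS]{AS} M.~Aganagic and S.~Shakirov, \emph{Knot homology from refined Chern-Simons theory}, arXiv:1105.5117.

\bibitem[AK]{AK} A.~Altman and S.~Kleiman, \emph{Bertini theorems for hypersurface sections containing a subscheme}, Comm. Algebra \textbf{7} (1979).

\bibitem[Arb]{Arb} N.~Arbesfeld, \emph{K-theoretic descendent series for Hilbert schemes of points on surfaces}, SIGMA \textbf{18} (2022), 078.

\bibitem[Ar1]{Ar1} D.~Arinkin, \emph{Cohomology of line bundles on compactified Jacobians}, Math. Res. Lett. \textbf{18} (2011); arXiv:0705.0190.

\bibitem[Ar2]{Ar2} D.~Arinkin, \emph{Autoduality of compactified Jacobians for curves with plane singularities}, J. Algebraic Geom. \textbf{22} (2013); arXiv:1001.3868.

\bibitem[Be]{Be} A.~Beauville, \emph{Counting rational curves on K3 surfaces}, Duke Math. J. \textbf{97} (1999).

\bibitem[BK]{BK} I.~Burban and B.~Kreu{\ss}ler, \emph{Derived categories of irreducible projective curves of arithmetic genus one}, Compos. Math. \textbf{142} (2006).

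\bibitem[CNO]{CNO} E.~Carlsson, N.~Nekrasov and A.~Okounkov, \emph{Five dimensional gauge theories and vertex operators}, arXiv:1308.2465.

\bibitem[Ch]{Ch} I.~Cherednik, \emph{Macdonald's evaluation conjectures and difference Fourier transform}, Invent. Math. \textbf{122} (1995).

\bibitem[DGNPY]{DGNPY} M.~Dedushenko, S.~Gukov, H.~Nakajima, D.~Pei and K.~Ye, \emph{3d TQFTs from Argyres-Douglas theories}, arXiv:1809.04638.

\bibitem[FGS]{FGS} B.~Fantechi, L.~G\"ottsche and D.~van Straten, \emph{Euler number of the compactified Jacobian and multiplicity of rational curves}, J. Algebraic Geom. \textbf{8} (1999).

\bibitem[FPYY]{FPYY} L.~Fredrickson, D.~Pei, W.~Yan and K.~Ye, \emph{Argyres-Douglas theories, chiral algebras and wild Hitchin characters}, arXiv:1701.08782.

\bibitem[GN]{GN} E.~Gorsky and A.~Negu\c t, \emph{Refined knot invariants and Hilbert schemes}, arXiv:1304.3328.

\bibitem[H1]{H1} M.~Haiman, \emph{Hilbert schemes, polygraphs and the Macdonald positivity conjecture}, J. Amer. Math. Soc. \textbf{14} (2001).

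\bibitem[H2]{H2} M.~Haiman, \emph{Vanishing theorems and character formulas for the Hilbert scheme of points in the plane}, Invent. Math. \textbf{149} (2002).

\bibitem[Ki]{Ki} A.~Kirillov, Jr., \emph{On an inner product in modular tensor categories}, J. Amer. Math. Soc. \textbf{9} (1996).

\bibitem[KSY]{KSY} C.~Koz\c caz, S.~Shakirov and W.~Yan, \emph{Argyres-Douglas theories, modularity of minimal models and refined Chern-Simons}, arXiv:1801.08316.

\bibitem[Mac]{Mac} I.~G.~Macdonald, \emph{Symmetric functions and Hall polynomials}, 2nd ed., Oxford University Press, 1995.

\bibitem[Mu1]{Mu1} S.~Mukai, \emph{Semi-homogeneous vector bundles on an abelian variety}, J. Math. Kyoto Univ. \textbf{18} (1978).

\bibitem[Mu2]{Mu2} S.~Mukai, \emph{Duality between $D(X)$ and $D(\hat X)$ with its application to Picard sheaves}, Nagoya Math. J. \textbf{81} (1981).

\bibitem[Na]{Na} H.~Nakajima, \emph{Refined Chern-Simons theory and Hilbert schemes of points on the plane}, arXiv:1211.5821.

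\bibitem[Ng]{Ng} B.~C.~Ng\^o, \emph{Le lemme fondamental pour les alg\`ebres de Lie}, Publ. Math. IH\'ES \textbf{111} (2010).

\bibitem[OY]{OY} A.~Oblomkov and Z.~Yun, \emph{Geometric representations of graded and rational Cherednik algebras}, Adv. Math. \textbf{292} (2016).

\bibitem[Sc]{Sc} L.~Scala, \emph{Cohomology of the Hilbert scheme of points on a surface with values in representations of tautological bundles}, Duke Math. J. \textbf{150} (2009).

\bibitem[Th]{Th} R.~W.~Thomason, \emph{Une formule de Lefschetz en $K$-th\'eorie \'equivariante alg\'ebrique}, Duke Math. J. \textbf{68} (1992).

\bibitem[VV]{VV} M.~Varagnolo and E.~Vasserot, \emph{Finite-dimensional representations of DAHA and affine Springer fibers: the spherical case}, Duke Math. J. \textbf{147} (2009).

\end{thebibliography}

\end{document}
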